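# Trivial zeros of $p$-adic $L$-functions of Hilbert modular forms at near central points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the formula conjectured by Benois for the leading term of the $p$-adic $L$-function of a Hilbert modular form at the near central point. The prime $p$ is totally split and prime to the level, and the number of exceptional primes is arbitrary. The proof replaces Kato's Euler system by Eisenstein congruences of finite slope on $SO(2,4)$.

**Contents**

- §0. Introduction
- §1. Preliminaries
- §2. The $\ell$-invariant
- §3. Modular forms on $SO(2,4)$
- §4. Trivial zeros of Hilbert modular forms

## §0. Introduction

**0.1. Trivial zeros of Hilbert modular forms.** Let $F$ be a totally real field of degree $d$ and let $p$ be an odd prime which splits completely in $F$. We fix an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_p$. It identifies the real places of $F$ with the set $\Sigma$ of primes above $p$.

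Let $\pi$ be the unitary cuspidal representation of $GL_2(\mathbb A_F)$ attached to a Hilbert newform of odd weights $k_{\mathfrak p}=2m_{\mathfrak p}+1\geqslant 3$, level prime to $p$ and character $\varepsilon$. The centre of the functional equation of $L(\pi,s)$ is $1/2$, and we study the near central point $s=1$. Let $V$ be the $p$-adic Galois representation with $L(V,s)=L(\pi,s)$. For $\mathfrak p\in\Sigma$ write
$$L_{\mathfrak p}(\pi,s)^{-1}=(1-\alpha_{\mathfrak p}p^{-m_{\mathfrak p}-s})(1-\beta_{\mathfrak p}p^{-m_{\mathfrak p}-s}).$$
Throughout, the refinement $\alpha=(\alpha_{\mathfrak p})$ is regular and of non-critical slope:

**(R)** $\alpha_{\mathfrak p}\neq\beta_{\mathfrak p}$ and $v_p(\alpha_{\mathfrak p})<k_{\mathfrak p}-1$ for all $\mathfrak p\in\Sigma$.

The associated $p$-adic $L$-function ([BDJ], [BH]) satisfies
$$L_{p,\alpha}(\pi,1)=\prod_{\mathfrak p\in\Sigma}\Bigl(1-\frac{p^{m_{\mathfrak p}}}{\alpha_{\mathfrak p}}\Bigr)\Bigl(1-\frac{\beta_{\mathfrak p}}{p^{m_{\mathfrak p}+1}}\Bigr)\,\widetilde L(\pi,1),\tag{1}$$
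where $\widetilde L(\pi,1)$ is the algebraic part of $L(\pi,1)$. It is non-zero by [JS]. Put
$$\Sigma_0=\{\mathfrak p\in\Sigma:\alpha_{\mathfrak p}=p^{m_{\mathfrak p}}\},\qquad r=|\Sigma_0|.$$
Each prime of $\Sigma_0$ produces a trivial zero, and $\pi$ is never ordinary at such a prime.

**0.2. Known results.** Trivial zeros at the central point were discovered in [MTT]. They come from Steinberg primes, and their $\mathcal L$-invariant is local. The method of Greenberg and Stevens [GS] applies there because of the functional equation. For Hilbert modular forms the central case was treated by Mok [Mok], Spiess [Sp] and Barrera, Dimitrov and Jorza [BDJ].

Extending the work of Greenberg [Gr], Benois defined an $\ell$-invariant for non-ordinary representations and stated a general conjecture ([Be1], [Be3]). At a near central point this invariant is global. For $F=\mathbb Q$ he proved the conjecture in [Be2], using Kato's zeta element [Ka]. Benois and Horte [BeH] later used Beilinson–Flach elements to study Rankin–Selberg convolutions. These classes are not available for $F\neq\mathbb Q$.

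**0.3. The main result.** The invariant $\ell_\alpha(\pi)$ is a determinant of size $r$, recalled in Section 2.2. As in [Be1] and [Be2], it is defined under the condition

**(S)** $H^1_f(F,V(1))=H^1_f(F,V^*)=0$.

**Theorem A.** *Assume (R) and (S). Then*
$$L_{p,\alpha}(\pi,1+s)=\ell_\alpha(\pi)\;\mathcal E^+\;\widetilde L(\pi,1)\;s^r+O(s^{r+1}),$$
*where*
$$\mathcal E^+=\prod_{\mathfrak p\in\Sigma_0}\Bigl(1-\frac{\varepsilon(\mathfrak p)}{p}\Bigr)\prod_{\mathfrak p\notin\Sigma_0}\Bigl(1-\frac{p^{m_{\mathfrak p}}}{\alpha_{\mathfrak p}}\Bigr)\Bigl(1-\frac{\beta_{\mathfrak p}}{p^{m_{\mathfrak p}+1}}\Bigr).$$

**Remarks.** 1) Condition (S) belongs to the statement of the conjecture, and we do not prove it. It is predicted by the Bloch–Kato conjecture and is a theorem of Kato for $F=\mathbb Q$. In that case Theorem A is the formula of [Be2], now obtained without an explicit reciprocity law.

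2) There is no hypothesis on the residual representation, the tame level or $\varepsilon$. Leopoldt's conjecture is not used.

3) Every value of $r$ occurs. For example, let $\pi$ be induced from an anticyclotomic character of a CM extension in which all $\mathfrak p$ are inert. Then $\{\alpha_{\mathfrak p},\beta_{\mathfrak p}\}=\{\pm p^{m_{\mathfrak p}}\}$, and $\Sigma_0$ can be any subset of $\Sigma$.

4) An exceptional prime of local degree greater than one has critical slope, which is why we take $p$ split. We do not treat forms ramified at $p$, and we do not prove that $\ell_\alpha(\pi)\neq0$.

**0.4. Eisenstein congruences.** Let $\Omega$ be a neighbourhood of $(\pi,\alpha)$ in the eigenvariety, with the cyclotomic variable included. It has dimension $d+1$ and carries two functions: the $p$-adic $L$-function $\mathcal L$ and the determinant $\mathcal L^{\rm alg}$ of Pottharst's Selmer complex. We deduce Theorem A from the following local form of the main conjecture.

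**Theorem B.** *Assume (R). Then $\mathcal L$ divides $\mathcal L^{\rm alg}$ in the local ring of $\Omega$ at $(\pi,\alpha)$. If (S) also holds, they generate the same ideal.*

That the $\ell$-invariant governs the leading term of $\mathcal L^{\rm alg}$ goes back to [Gr] and [Be3]. We determine the remaining constant with an improved $p$-adic $L$-function, an idea of [GS].

The divisibility is proved by Ribet's method. Skinner and Urban [SU] used Klingen Eisenstein series on $U(2,2)$ for ordinary elliptic forms, and Wan [Wa] extended this to ordinary Hilbert forms. For non-ordinary forms over $\mathbb Q$ see [CLW], which also uses Euler systems. Eisenstein congruences were applied to abelian trivial zeros in [DDP] and [DKV].

We use the same Eisenstein series, viewed on $SO(2,4)$, and test it against a single period $\mathcal P$, the Shalika period of $U(2,2)$. This period serves two purposes.

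- On the Eisenstein series it equals a quotient of $p$-adic $L$-functions whose numerator is a unit. So every zero of $\mathcal L$ forces a congruence with a cusp form on which $\mathcal P\neq0$.
- Such cusp forms are theta lifts from $Sp_4$ ([GRS], [Mo]). So they have five-dimensional Galois representations, and the Selmer classes we obtain belong to $V$ itself and not to an auxiliary quadratic twist.

The period interpolates along certain lines in $\Omega$, and these lines are Zariski dense. The construction of Selmer classes follows Bellaïche and Chenevier [BC].

**0.5. The plan of the paper.** In §1 we collect facts on the family and its $p$-adic $L$-functions. In §2 we define $\mathcal L^{\rm alg}$ and $\ell_\alpha(\pi)$ and reduce both theorems to the divisibility. The automorphic computations are in §3. The divisibility is proved in §4.

## §1. Preliminaries

**1.1. $(\varphi,\Gamma)$-modules** (see [Be2, §1.2], [KPX]). Let $L$ be a finite extension of $\mathbb Q_p$, enlarged whenever necessary. The cyclotomic character $\chi$ has weight $+1$, and $\langle\chi\rangle$ is its pro-$p$ part. Frobenius elements are geometric. We write $\mathbf D_{\mathfrak p}(M)$ for the $(\varphi,\Gamma)$-module over the Robba ring attached to $M|_{G_{F_{\mathfrak p}}}$. For a character $\delta$ of $\mathbb Q_p^*$, the corresponding module of rank one is $\mathcal R(\delta)=\mathcal Re_\delta$. Let $x$ be the identity character and $x^{\mathbb N}=\{x^i:i\geqslant0\}$.

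One has $H^0(\mathcal R(\delta))\neq0$ exactly when $\delta^{-1}\in x^{\mathbb N}$, and $H^2(\mathcal R(\delta))\neq0$ exactly when $\delta=|x|x^i$ with $i\geqslant1$. In all other cases $H^1(\mathcal R(\delta))$ is a line.

Let $m\geqslant0$ and let $\gamma$ generate $\Gamma$. For $\delta=x^{-m}$ the space $H^1(\mathcal R(\delta))$ has the basis
$$\mathbf x=-{\rm cl}(t^me_\delta,0),\qquad \mathbf y=\log\chi(\gamma)\,{\rm cl}(0,t^me_\delta),\tag{2}$$
and $H^1_f=L\mathbf x$. If $\delta\ne x^{-m}$ agrees with $x^{-m}$ on $\mathbb Z_p^*$, then $H^1_f=0$.

Over an affinoid algebra, Galois cohomology and $(\varphi,\Gamma)$-cohomology are computed by perfect complexes which commute with base change ([KPX], [Po]).

**1.2. The family** (see [BDJ, §2], [BH, §6], [Liu]). By (R), the eigenvariety is étale over the weight space at $(\pi,\alpha)$, and the triangulations extend to a neighbourhood. We take this neighbourhood to be a closed polydisc $\Omega=\Delta\times D$, with coordinates $\mathbf b=(b_{\mathfrak p})\in\Delta$ and $s\in D$ and with centre $o=(\mathbf m,0)$. We shrink it freely. Put
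$$a_{\mathfrak p}=b_{\mathfrak p}+2s.$$
The family has the following properties.

i) There is a free $\mathcal O(\Omega)$-module $\mathbf V$ of rank two with a continuous action of $G_F$. Its fibres are absolutely irreducible, $\mathbf V_o=V$ and $\det\mathbf V=\varepsilon\langle\chi\rangle^{2s}$.

ii) Each $\alpha_{\mathfrak p}$ extends to a unit on $\Omega$ of constant valuation $h_{\mathfrak p}\geqslant 0$. There is an exact sequence
$$0\to\mathcal R(\delta_{\mathfrak p})\to\mathbf D_{\mathfrak p}(\mathbf V)\to\mathcal R(\delta'_{\mathfrak p})\to0$$
with $\delta_{\mathfrak p}(p)=\alpha_{\mathfrak p}$ and $\delta_{\mathfrak p}=x^{m_{\mathfrak p}}\langle x\rangle^{a_{\mathfrak p}-m_{\mathfrak p}}$ on $\mathbb Z_p^*$. Thus $\mathbf V$ has weights $a_{\mathfrak p}$ and $-b_{\mathfrak p}$.

iii) Fix a sufficiently divisible integer $N_0$, a multiple of $2(p-1)$. Call $y=(\mathbf b,s)\in\Omega$ *arithmetic* if $s$ and all $b_{\mathfrak p}-m_{\mathfrak p}$ lie in $N_0\mathbb Z$, all $a_{\mathfrak p},b_{\mathfrak p}$ are positive, and all $a_{\mathfrak p}+b_{\mathfrak p}$ are large. Then $\mathbf V_y$ corresponds to $\pi_y|\cdot|^s$, where $\pi_y$ is unitary cuspidal of weights $a_{\mathfrak p}+b_{\mathfrak p}+1$ and unramified at $p$. The Satake parameters of $\pi_y|\cdot|^s$ at $\mathfrak p$ are
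$$u_{\mathfrak p}=\alpha_{\mathfrak p}p^{-a_{\mathfrak p}},\qquad u'_{\mathfrak p}=\varepsilon(\mathfrak p)p^{b_{\mathfrak p}}/\alpha_{\mathfrak p}.$$
We use the same notation at $y=o$. By the Jacquet–Shalika bound, their complex absolute values satisfy
$$p^{-s-1/2}<|u_{\mathfrak p}|,\ |u'_{\mathfrak p}|<p^{-s+1/2}.\tag{3}$$

iv) At $v\nmid p$, the inertial type of $\mathbf V$ and the rank of its monodromy operator are constant. For the monodromy this holds because $\pi_v$ is generic. Hence the $\pi_y$ have the same conductor as $\pi$, and their Euler factors at $v$ vary analytically.

Two lines through $o$ will be used. The *cyclotomic line* is $\mathbf b=\mathbf m-s$. On it $\mathbf V=V\otimes\langle\chi\rangle^s$ and the $\alpha_{\mathfrak p}$ are constant. The *improved line* $\Omega^*$ is $\mathbf a=\mathbf m$.

**1.3. $p$-adic $L$-functions.** Let $S_0$ be the set of primes dividing $2$, the different of $F$ or the conductor of $\pi$. Choose a CM quadratic extension $K/F$, unramified at $p$, whose character $\eta$ satisfies
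$$H^0(F_v,V\otimes\eta)=0\quad(v\in S_0),\qquad \eta(\mathfrak p)\beta_{\mathfrak p}\neq p^{m_{\mathfrak p}}\quad(\mathfrak p\in\Sigma).\tag{4}$$
This is possible because $F_v^*$ has at least four characters of order dividing two, and the first condition excludes at most two of them.

Let $S$ be the union of $S_0$ and the primes ramified in $K$. The first condition in (4) then holds on all of $S$. Let $G_S$ be the Galois group of the maximal extension of $F$ unramified outside $S$, $p$ and $\infty$. For $y$ arithmetic or $y=o$, and $\xi\in\{1,\eta\}$, put
$$\Lambda(y,\xi,j)=L^S(\pi_y\otimes\xi,s+j)\prod_{\mathfrak p}\frac{\Gamma(a_{\mathfrak p}+j)}{(2\pi i)^{a_{\mathfrak p}+j}}.$$
Finally put $\mathcal E_{\mathfrak p}=1-p^{m_{\mathfrak p}}/\alpha_{\mathfrak p}\in\mathcal O(\Omega)$.

**Proposition 1.3.1.** *There exist $\mathcal L,\mathcal L_\eta\in\mathcal O(\Omega)$, $\mathcal L^*\in\mathcal O(\Omega^*)$ and $\zeta\in\mathcal O(D)$ with the following properties.*

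*i) On the cyclotomic line, $\mathcal L=L_{p,\alpha}(\pi,1+s)$.*

*ii) For $y$ arithmetic or $y=o$ there is a constant $c_y\neq0$ such that*
$$\mathcal L(y)=c_y\,\Lambda(y,1,1)\prod_{\mathfrak p}\Bigl(1-\frac1{u_{\mathfrak p}}\Bigr)\Bigl(1-\frac{u'_{\mathfrak p}}p\Bigr),$$
$$\mathcal L_\eta(y)=c_y\,\Lambda(y,\eta,0)\prod_{\mathfrak p}\Bigl(1-\frac{\eta(\mathfrak p)}{pu_{\mathfrak p}}\Bigr)\bigl(1-\eta(\mathfrak p)u'_{\mathfrak p}\bigr).$$
*The function $\mathcal L_\eta$ is a unit.*

*iii) On $\Omega^*$ one has $\mathcal L=\mathcal L^*\prod_{\mathfrak p}\mathcal E_{\mathfrak p}$, and $\mathcal L^*(o)=\widetilde L(\pi,1)\prod_{\mathfrak p}(1-\beta_{\mathfrak p}p^{-m_{\mathfrak p}-1})$.*

*iv) For $y$ arithmetic with $s>0$,*
$$\zeta(s)=L^S(\varepsilon,2s+1)\prod_{\mathfrak p}\frac{(2s)!}{(2\pi i)^{2s+1}}\Bigl(1-\frac1{u_{\mathfrak p}u'_{\mathfrak p}}\Bigr).$$

*Proof.* The function $\mathcal L$ is constructed in [BDJ, §4] and [BH, §8]. An eigenclass $\Phi$ in overconvergent cohomology is evaluated on the automorphic cycle. This gives distributions on $O_F\otimes\mathbb Z_p$, and $\mathcal L$ is the integral of $z^{\mathbf a}$ over the units.

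On $\Omega^*$ the integrand is the fixed polynomial $z^{\mathbf m}$, so it can be integrated over all of $O_F\otimes\mathbb Z_p$. This defines $\mathcal L^*$. Since $\Phi$ is a $U_{\mathfrak p}$-eigenclass, restricting the integral to the multiples of $\mathfrak p$ multiplies it by $p^{m_{\mathfrak p}}/\alpha_{\mathfrak p}$. This gives iii). It is the improved $p$-adic $L$-function of [BDJ, §4] for $\mathsf w=1$.

To define $\mathcal L_\eta$, apply to $\Phi$ the usual operator of twisting by $\eta$, and integrate $z^{\mathbf a-1}$. The twisting operator acts away from $p$ and commutes with specialization. As $\eta$ is totally odd, the two critical values in ii) have the same sign, hence the same period. The Gauss sums, the powers of the discriminant and of the conductors, and the Euler factors at $S$ are units near $o$, and we absorb them into $c_y$ and $\mathcal L_\eta$. For the Euler factors this follows from (4) and from the absence of a pole of $L_v(\pi,s)$ at $s=1$.

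We have $L(\pi\otimes\eta,0)\neq0$ by [JS] and the functional equation. With (3) and (4) this gives $\mathcal L_\eta(o)\neq0$.

Finally, $\zeta$ is the Deligne–Ribet function [DR] of $\varepsilon^{-1}$ at $-2s$, rewritten by the complex functional equation and multiplied by a unit. ∎

**Lemma 1.3.2.** *None of the functions $\mathcal L(\mathbf m,s)$, $\mathcal L(\mathbf b,0)$ and $(\alpha_{\mathfrak p}^2-p^{2m_{\mathfrak p}})|_{\Omega^*}$ vanishes identically.*

*Proof.* At an arithmetic point with $s\geqslant0$ we have $L^S(\pi_y,s+1)\ne0$ and $v_p(u_{\mathfrak p})<0$, and $u'_{\mathfrak p}\neq p$ by (3). So $\mathcal L(y)\neq0$, which settles the first two cases. At an arithmetic point of $\Omega^*$ we have $s<0$, so $|u_{\mathfrak p}|>1$ by (3). ∎

## §2. The $\ell$-invariant

**2.1. The Selmer complex.** The fibres of $\mathbf V^*$ have no invariants. So near $o$ the complex $R\Gamma(G_S,\mathbf V^*)$ is represented by a map of free modules $\partial:C^1\to C^2$ which vanishes at $o$. By the Euler characteristic formula, ${\rm rk}\,C^1-{\rm rk}\,C^2=d$.

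Consider the localization maps
$$R\Gamma(G_S,\mathbf V^*)\to R\Gamma(\mathcal R(\delta_{\mathfrak p}^{-1})).$$
If $\mathfrak p\notin\Sigma_0$, the target is free of rank one in degree one, by Section 1.1. The map is then given by a linear form $Y_{\mathfrak p}$ on $C^1$.

Let $\mathfrak p\in\Sigma_0$, so that $\delta_{\mathfrak p}=x^{m_{\mathfrak p}}$ at $o$. The $\mathcal O(\Omega)$-module generated by $t^{m_{\mathfrak p}}e_{\delta_{\mathfrak p}^{-1}}$ is stable under $\varphi$ and $\Gamma$. By (2), its Herr complex maps to that of $\mathcal R(\delta_{\mathfrak p}^{-1})$ by an isomorphism on $H^0$ and $H^1$ at $o$. Since $H^2(\mathcal R(x^{-m_{\mathfrak p}}))=0$, the target is represented in degrees $0$ and $1$ by
$$\mathcal O(\Omega)\to\mathcal O(\Omega)\mathbf x\oplus\mathcal O(\Omega)\mathbf y,\qquad1\mapsto\mathcal E_{\mathfrak p}\mathbf x-\kappa_{\mathfrak p}\mathbf y,\qquad \kappa_{\mathfrak p}=\frac{1-\langle\chi(\gamma)\rangle^{m_{\mathfrak p}-a_{\mathfrak p}}}{\log\chi(\gamma)}.$$
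Write the localization map as $X_{\mathfrak p}\mathbf x+Y_{\mathfrak p}\mathbf y$, where $X_{\mathfrak p}$ and $Y_{\mathfrak p}$ are linear forms on $C^1$.

Let $\Theta:C^1\to C^2\oplus\mathcal O(\Omega)^\Sigma$ be the map with components
$$\partial,\qquad Y_{\mathfrak p}\quad(\mathfrak p\notin\Sigma_0),\qquad \mathcal E_{\mathfrak p}Y_{\mathfrak p}+\kappa_{\mathfrak p}X_{\mathfrak p}\quad(\mathfrak p\in\Sigma_0).$$
We set $\mathcal L^{\rm alg}=\det\Theta$. Up to a unit, this is the determinant of the Selmer complex of [Po].

Let $z\in\Omega$ be a point at which $\delta_{\mathfrak p}\neq x^{m_{\mathfrak p}}$ for all $\mathfrak p$, and let $\bar A$ be an Artinian quotient of its local ring. For $\mathfrak p\in\Sigma_0$, one of $\mathcal E_{\mathfrak p}$ and $\kappa_{\mathfrak p}$ is a unit at $z$. Therefore
$$\ker(\Theta\otimes\bar A)=\ker\Bigl(H^1(G_S,\mathbf V^*\otimes\bar A)\to\bigoplus_{\mathfrak p}H^1(\mathcal R_{\bar A}(\delta_{\mathfrak p}^{-1}))\Bigr).\tag{5}$$

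**2.2. The $\ell$-invariant.** In this section we assume (S). No $L_v(\pi,s)$ has a pole at $s=1$, so $H^0(F_v,V(1))=0$ for all finite $v$. Hence $H^2(F_v,V^*)=0$, and $H^1(F_v,V^*)=H^1_f(F_v,V^*)$ for $v\nmid p$. The Poitou–Tate sequence now gives $C^2=0$ and
$$H^1(G_S,V^*)\simeq\bigoplus_{\mathfrak p}H^1(F_{\mathfrak p},V^*)/H^1_f(F_{\mathfrak p},V^*).$$

At $o$ we have $H^2(\mathcal R(\delta_{\mathfrak p}'^{-1}))=0$, because $u'_{\mathfrak p}\ne p$. So $H^1(F_{\mathfrak p},V^*)\to H^1(\mathcal R(\delta_{\mathfrak p}^{-1}))$ is onto. This map respects $H^1_f$, and $Y_{\mathfrak p}$ is the coordinate modulo $H^1_f$. It follows that $(Y_{\mathfrak p}):C^1\to\mathcal O(\Omega)^\Sigma$ is surjective at $o$, hence an isomorphism near $o$.

Let $(c_{\mathfrak q})$ be the basis of $C^1$ dual to the $Y_{\mathfrak p}$, and put $X_{\mathfrak{pq}}=X_{\mathfrak p}(c_{\mathfrak q})$.

**Definition.** $\ell_\alpha(\pi)=\det\bigl(X_{\mathfrak{pq}}(o)\bigr)_{\mathfrak p,\mathfrak q\in\Sigma_0}$.

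For $F=\mathbb Q$ this says that the global classes span the line through $\mathbf y+\ell_\alpha(\pi)\mathbf x$, which is the definition in [Be2, §2.1]. In general it is the determinant of [Be1] in the same normalization.

**Proposition 2.2.1.** *Assume (S), and assume that $\mathcal L$ divides $\mathcal L^{\rm alg}$ at $o$. Then the quotient is a unit and Theorem A holds.*

*Proof.* In the basis $(c_{\mathfrak q})$,
$$\mathcal L^{\rm alg}=\det\Bigl({\rm diag}(\mathcal E_{\mathfrak p})+{\rm diag}(\kappa_{\mathfrak p})\,(X_{\mathfrak{pq}})\Bigr)_{\mathfrak p,\mathfrak q\in\Sigma_0}.\tag{6}$$
Write $\mathcal L^{\rm alg}=g\mathcal L$. On $\Omega^*$ all $\kappa_{\mathfrak p}$ vanish, so Proposition 1.3.1 iii) gives
$$\prod_{\mathfrak p\in\Sigma_0}\mathcal E_{\mathfrak p}=g\,\mathcal L^*\prod_{\mathfrak p\in\Sigma}\mathcal E_{\mathfrak p}.$$
By Lemma 1.3.2 we may cancel the left-hand side. Evaluating at $o$, we get $g(o)\,\mathcal E^+\widetilde L(\pi,1)=1$.

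On the cyclotomic line, $\mathcal E_{\mathfrak p}=0$ and $\kappa_{\mathfrak p}=s+O(s^2)$ for $\mathfrak p\in\Sigma_0$. There (6) equals $\ell_\alpha(\pi)s^r+O(s^{r+1})$. Dividing by $g$ gives Theorem A. ∎

Condition (S) is not used again.

## §3. Modular forms on $SO(2,4)$

**3.1. The period $\mathcal P$.** Let $W=Fe_1\oplus W_1\oplus Fe_{-1}$ and $W_1=Fe_2\oplus K\oplus Fe_{-2}$, with the quadratic form
$$Q\Bigl(\sum x_ie_i+\xi\Bigr)=x_1x_{-1}+x_2x_{-2}-N_{K/F}(\xi).$$
Put $(w,w')=Q(w+w')-Q(w)-Q(w')$ and $G=SO(W)$. For $\nu\in W_1$, let $\mathbf n(\nu)\in G$ fix $e_1$ and act by
$$w\mapsto w-(w,\nu)e_1\quad(w\in W_1),\qquad e_{-1}\mapsto e_{-1}+\nu-Q(\nu)e_1.$$

At a real place, let $\mathfrak H$ be the set of $Z\in W_1\otimes\mathbb C$ with $Q({\rm Im}\,Z)>0$ and $({\rm Im}\,Z,e_2)>0$. The vectors $\widetilde Z=\mathbf n(Z)e_{-1}$ trivialize an isotropic line bundle $\omega$, and $\mathbf n(Z)$ identifies $W_1\otimes\mathbb C$ with $\omega^\perp/\omega$.

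A *modular form of weight $(\mathbf a,\mathbf b)$ and level $\mathcal K$* is a holomorphic $G(F)^+$-invariant section of
$$\boxtimes_{\mathfrak p}\ \omega^{a_{\mathfrak p}+2}\otimes{\rm Sym}_0^{b_{\mathfrak p}-1}(\omega^\perp/\omega)$$
over $\mathfrak H^\Sigma\times G(\mathbb A_f)/\mathcal K$. Here ${\rm Sym}_0$ is spanned by the powers of isotropic vectors. The infinitesimal character of such a form is $(a_{\mathfrak p},b_{\mathfrak p},0)$. With $\mathbf e(z)=\exp(2\pi iz)$, its Fourier expansion is
$$\mathcal F(Z,g)=\sum_{T\in W_1}c(T,g)\,\mathbf e\Bigl(\sum_{\mathfrak p}(T,Z_{\mathfrak p})\Bigr).$$
We call $c(T,g)$ a *boundary coefficient* if $Q(T)=0$ and $g\in G(\mathbb A_f^p)$.

For $v\notin S\cup\Sigma$ we take $\mathcal K_v$ to be the stabilizer of the standard lattice. For $\mathfrak p\in\Sigma$ we take the subgroup of this stabilizer which fixes the line $\langle e_1\rangle$ modulo $\mathfrak p$. Let $t_{\mathfrak p}$ multiply $e_{\pm1}$ by $p^{\pm1}$ and fix $W_1$, and put
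$$U_{\mathfrak p}=p^{a_{\mathfrak p}-2}[\mathcal Kt_{\mathfrak p}\mathcal K].$$
An unramified representation of $G(F_v)$ has a Satake parameter $\phi_v\in O_6(\mathbb C)$ of determinant $\eta(v)$. Let $\mathcal H$ be the $\mathbb Z_{(p)}$-algebra generated by the Hecke operators that give the coefficients of $\det(1-\phi_vX)$, for $v\notin S\cup\Sigma$.

Put $T_0=e_2+e_{-2}$. Its stabilizer $H$ in $SO(W_1)$ is a totally definite form of $SO(3)$. Define
$$\mathcal P(\mathcal F)=\int_{H(F)\backslash H(\mathbb A_f)}\bigl(c(T_0,h),T_0^{\mathbf b-1}\bigr)\,dh.$$
By weak approximation, this is a finite sum over elements $h\in H(\mathbb A_f^p)$. The sum depends on $\mathbf b$ and $\mathcal K$, but not on $\mathbf a$.

If $\mathcal F$ is a spherical eigenform at $\mathfrak p$, Sugano's formula ([Su]; see also [GPSR]) for the trivial representation of $H$ reads
$$\sum_{j\geqslant0}p^{-ja_{\mathfrak p}}\,\mathcal P(U_{\mathfrak p}^j\mathcal F)\,X^j=\mathcal P(\mathcal F)\,\frac{(1-X)(1-X/p)(1-X^2)}{\det(1-\phi_{\mathfrak p}X)}.\tag{7}$$

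**3.2. Eisenstein series.** Call $\mathbf b\in\Delta$ *admissible* if $b_{\mathfrak p}\in m_{\mathfrak p}+N_0\mathbb Z$ and $b_{\mathfrak p}>h_{\mathfrak p}+1$ for all $\mathfrak p$. Fix such a $\mathbf b$ and put $A=\mathcal O(D)$. We restrict functions on $\Omega$ to $\{\mathbf b\}\times D$ and view them in $A$. In particular $u'_{\mathfrak p}$ is a unit of $A$, of valuation greater than $1$.

Let $\lambda:\mathcal H[U_{\mathfrak p}:\mathfrak p\in\Sigma]\to A$ be the system of eigenvalues given by
$$\phi_v=\bigl((\mathbf V\oplus1\oplus\mathbf V^*)\otimes\eta\oplus1\bigr)({\rm Fr}_v),\qquad U_{\mathfrak p}=\eta(\mathfrak p)\alpha_{\mathfrak p}.\tag{8}$$

**Proposition 3.2.1.** *There are a level $\mathcal K$, independent of $\mathbf b$, a unit $\mu\in A^*$ and analytic functions $c_{T,g}$ on $D$ with the following property. For every arithmetic $y=(\mathbf b,s)$ with $s$ large, there is a form $E_y$ of weight $(\mathbf a,\mathbf b)$ and level $\mathcal K$ such that*

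*i) its eigenvalues are $\lambda(s)$;*

*ii) its boundary coefficients are $\mathcal L(y)\,c_{T,g}(s)$;*

*iii) $\mathcal P(E_y)=\mu(s)$.*

*Proof.* 1) *The section.* Let $P$ be the stabilizer of $\langle e_1,e_2\rangle$. Its Levi factor is $GL_2\times SO(K)$ and its modulus character is $|\det|^3$. Put $\pi'=\pi_y\otimes\eta$. We specify a vector $f\in{\rm Ind}_P^G(\pi'|\det|^s\otimes1)$ by its Whittaker function $\prod_v\mathcal W_v$, that is, by its Fourier coefficient of index $e_2$.

For finite $v\notin S$, let $\mathcal W_v$ be spherical with $\mathcal W_v(1)=1$.

At a real place, attach to a basis $(w_1,w_2)$ of an isotropic plane the holomorphic section
$$\Phi_{w_1,w_2}(Z)=(w_1,\widetilde Z)^{-a-2}\,\mathbf e(\theta)\,(w_2-\theta w_1)^{b-1},\qquad\theta=\frac{(w_2,\widetilde Z)}{(w_1,\widetilde Z)}.$$
The function $g\mapsto\Phi_{g^{-1}e_1,g^{-1}e_2}$ is left invariant under $SO(K)$ and under the unipotent radical of $P$. On $GL_2(\mathbb R)^+$ it is the holomorphic Whittaker function of weight $a+b+1$, with central character $z\mapsto z^{2s+3}$. We take it as $\mathcal W_v$.

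Let $g_0\in G(F)^+$ be the element whose inverse sends $(e_1,e_2,e_{-1},e_{-2})$ to $(e_2,-e_{-1},e_{-2},-e_1)$ and acts on $K$ by conjugation. For $v\in S$, choose a small compact open subgroup $\mathcal N_v$ of the unipotent radical opposite to $P$. Let $\mathcal W_v$ be supported on $P(F_v)\mathcal N_vg_0$, with
$$\mathcal W_v(q\,n\,g_0)=|\det q|^{s+3/2}\,\mathcal W_v^0(q)\qquad(q\in P(F_v),\ n\in\mathcal N_v).$$
Here $q$ acts through $GL_2$, and $\mathcal W^0_v$ is a fixed translate of the new vector of $\pi'_v$, normalized by $\mathcal W_v^0(1)=1$.

By 1.2 iv), the level of $f$ is independent of $y$. For $v\nmid p$, each value $\mathcal W_v(g)$ is a regular function of the supercuspidal support of $\pi'_v|\det|^s$. It is therefore analytic in $s$.

The series $E=\sum_{P(F)\backslash G(F)}f(\gamma\,\cdot)$ converges absolutely for $s>3/2$. It is a holomorphic Klingen series, with constant term $f$ along $P$ and with the Satake parameters (8). Hence a coefficient with $Q(T)=0$ vanishes unless $T=\gamma^{-1}e_2$ for some $\gamma\in SO(W_1)(F)^+$, and then
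$$c(T,g)=T^{\mathbf b-1}\prod_{v\nmid\infty}\mathcal W_v(\gamma g_v).\tag{9}$$

2) *Unfolding.* The set $P(F)\backslash G(F)$ is the set of isotropic planes in $W$. The planes containing $e_1$ contribute only to coefficients with $Q(T)=0$. By Witt's theorem, the other planes form one orbit under $\mathbf n(W_1)H(F)$. This orbit contains $\langle e_2,e_{-1}\rangle$, whose stabilizer is $\mathbf n(Fe_2)SO(K)$. Up to a volume, $\mathcal P(E)$ is therefore the product of the local integrals
$$I_v=\int_{\mathbf n(F_ve_2)SO(K_v)\backslash\mathbf n(W_{1,v})H(F_v)}\mathcal W_v\bigl(g_0\mathbf n(\nu)h\bigr)\,\psi_v\bigl(-(T_0,\nu)\bigr)\,d\nu\,dh.$$
Here $\psi$ is the standard additive character. At real places the integrand is paired with $T_0^{b-1}$.

For $v\in S$, the domain of integration embeds as an open subset of $P(F_v)\backslash G(F_v)$. If $\mathcal N_v$ is small, the integrand is the characteristic function of a neighbourhood of the base point. So $I_v$ is a positive constant.

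For finite $v\notin S$ we use the unramified computation of Bessel integrals ([GPSR], [JZ, §4]). Both $H$ and $SO(K)$ carry the trivial representation, and the result is
$$I_v=\frac{L_v(\pi'\times1_H,s+\frac12)}{L_v(\pi'\times1_{SO(K)},s+1)\,L_v(\pi',\wedge^2,2s+1)}=\frac{L_v(\pi_y\otimes\eta,s)}{L_v(\pi_y,s+1)\,L_v(\varepsilon,2s+1)}.\tag{10}$$
The second equality holds because $1_H$ and $1_{SO(K)}$ have parameters $|\cdot|^{1/2}\oplus|\cdot|^{-1/2}$ and $1\oplus\eta$.

3) *Real places.* Write $Z=\tau'e_2+\xi+\tau e_{-2}$ and $\rho=N(\xi)$. For the basis $(e_2,-e_{-1})$ we have $\theta=\tau'-\rho/\tau$. The vector $w_2-\theta w_1$ corresponds to $Z-\theta e_2\in W_1\otimes\mathbb C$, whose product with $T_0$ is $\tau+\rho/\tau$. So, up to a constant,
$$I_v=\int_{{\rm Im}\,\tau=1}\int_0^\infty\tau^{-a-2}\,\mathbf e(-\tau-\rho/\tau)\,(\tau+\rho/\tau)^{b-1}\,d\rho\,d\tau.$$
Expand the last factor and use
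$$\int_0^\infty\mathbf e(-\rho/\tau)(\rho/\tau)^j\,d\rho=\frac{j!\,\tau}{(2\pi i)^{j+1}},\qquad\int_{{\rm Im}\,\tau=1}\tau^{-l}\mathbf e(-\tau)\,d\tau=\frac{(-2\pi i)^l}{(l-1)!}.$$
By the beta integral,
$$I_v=(2\pi i)^{2s+1}\sum_{j=0}^{b-1}\binom{b-1}j\frac{(-1)^jj!}{(2s+1+j)!}=\frac{(2\pi i)^{2s+1}}{(2s)!}\int_0^1(1-w)^{2s+b-1}dw=\frac{(2\pi i)^{2s+1}}{a\,(2s)!}.\tag{11}$$

4) *Stabilization.* Fix $\mathfrak p$ and drop it from the notation. The eigenvalues of $p^{-a}U_{\mathfrak p}$ on the $\mathcal K_{\mathfrak p}$-invariants of the induced representation lie among $(\eta u)^{\pm1}$, $(\eta u')^{\pm1}$, $1$ and $\eta$. For $s$ large, $\eta u$ is a simple eigenvalue. Project $E$ to this eigenspace and multiply by $1-u'/u$.

The residue of (7) at $X=\eta/u$ shows that this operation multiplies $\mathcal P(E)$ by
$$\frac{1-\eta/(pu)}{(1-1/u)\,(1-1/(uu'))}.\tag{12}$$
It also changes $\mathcal W_{\mathfrak p}$. By the Iwasawa decomposition of $SO(W_1)$, formula (9) only requires its values at ${\rm diag}(1,p^{-j})\in GL_2$. By the formula for the spherical Whittaker function of $GL_2$, the new values are $(\eta p/u')^j$ for $j\geqslant0$ and $0$ for $j<0$. They are analytic in $s$.

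Let $E^\alpha$ be the form obtained by doing this for all $\mathfrak p$. Its boundary coefficients are analytic in $s$. Comparing (10), (11) and (12) with Proposition 1.3.1, we find
$$\mathcal P(E^\alpha)=c_0\,\frac{\mathcal L_\eta(y)}{\mathcal L(y)\,\zeta(s)}\prod_{\mathfrak p}\frac{1-u'_{\mathfrak p}/p}{1-\eta(\mathfrak p)u'_{\mathfrak p}},$$
with $c_0\neq0$ independent of $s$. The last product is a unit of $A$ because $v_p(u'_{\mathfrak p})>1$. The form $E_y=c_0^{-1}\mathcal L(y)\zeta(s)E^\alpha$ has the required properties. ∎

**3.3. Cusp forms with non-zero period.**

**Proposition 3.3.1.** *Let $a_{\mathfrak p}>b_{\mathfrak p}\geqslant2$. Let $\Pi$ be a cuspidal representation of $G$ containing a form of weight $(\mathbf a,\mathbf b)$ and level $\mathcal K$ on which $\mathcal P\neq0$. Then there is a semisimple orthogonal representation $\rho_\Pi:G_S\to GL_5(\overline{\mathbb Q}_p)$ with the following properties.*

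*i) For $v\notin S\cup\Sigma$, the eigenvalues of $\phi_v$ are those of $(\rho_\Pi\otimes\eta\oplus1)({\rm Fr}_v)$. Their complex absolute values are greater than $q_v^{-1/2}$.*

*ii) At $\mathfrak p$ it is de Rham, with weights $\pm a_{\mathfrak p},\pm b_{\mathfrak p},0$.*

*iii) Let $\eta(\mathfrak p)\alpha$ be an eigenvalue of $U_{\mathfrak p}$ on $\Pi^{\mathcal K}$, with $a_{\mathfrak p}>b_{\mathfrak p}+2|v_p(\alpha)|$. Then there is a non-zero map $\mathcal R(\delta)\to\mathbf D_{\mathfrak p}(\rho_\Pi)$, where $\delta(p)=\alpha$ and $\delta=x^{a_{\mathfrak p}}$ on $\mathbb Z_p^*$.*

*Proof.* We recall why the theta lift of $\Pi$ to $Sp_4$ is generic ([GRS], [Mo]). Its Whittaker coefficient unfolds to a sum over the pairs $(w_1,w_2)\in W^2$ with $w_1\neq0$, $Q(w_1)=(w_1,w_2)=0$ and $Q(w_2)=1$. These pairs form the orbit of $(e_1,T_0)$. So the coefficient is the integral, over the adelic orbit, of the Schwartz function against translates of the period.

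Take the Schwartz function standard at the finite places outside $S\cup\Sigma$. At these places the integrand is supported on the $\mathcal K_v$-orbit of $(e_1,T_0)$. At the remaining places, concentrate it near $(e_1,T_0)$. The integral is then non-zero.

If $\Pi$ had a non-zero lift to a smaller symplectic group, its infinitesimal character would have the form $(*,1,0)$ by [Pr]. This is excluded because $b_{\mathfrak p}\geqslant2$. By the tower property [Ra], the lift to $Sp_4$ is cuspidal. Let $\sigma$ be a generic constituent.

By [CKPSS, §7], $\sigma$ transfers to an isobaric sum of unitary self-dual cuspidal representations, of total degree five. The transfer has infinitesimal character $(\pm a_{\mathfrak p},\pm b_{\mathfrak p},0)$. By [BLGGT, Theorem 2.1.1] and [Ca], each summand has an orthogonal Galois representation satisfying local-global compatibility at all finite places. Let $\rho_\Pi$ be their sum. The unramified theta correspondence and the Jacquet–Shalika bound give i), and ii) follows from the infinitesimal character.

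For iii), drop $\mathfrak p$ and put $h=v_p(\alpha)$. The unramified character $p\mapsto\eta\alpha p^{-a}$ lies in the supercuspidal support of $\Pi_{\mathfrak p}$. Since $h-a<-2$, it is not a quadratic twist of any $|\cdot|^j$ with $|j|\leqslant2$. By Kudla's theorem [Ku], its twist by $\eta$ lies in the supercuspidal support of $\sigma_{\mathfrak p}$, and hence in that of the transfer. So $\varphi$ has an eigenvector $w\in\mathbf D_{\rm st}(\rho_\Pi)$ with eigenvalue $\alpha p^{-a}$.

Suppose $Nw\neq0$. The submodule generated by $w$ then has Newton number at most $2(h-a)$ and Hodge number at least $-a-b$. This contradicts weak admissibility. So $w$ is crystalline, and $t^aw\in\mathbf D_{\mathfrak p}(\rho_\Pi)$ defines the required map. ∎

**3.4. Families.** We keep $\mathbf b$ fixed and let only the parallel scalar weight vary. For this, Coleman's original construction suffices ([Co]; see [KL] and [MT] for totally real fields).

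**Proposition 3.4.1.** *There are an open disc $D^\circ\ni0$, independent of $\mathbf b$, and Banach spaces $M^0\subset M$ with the following properties. For each affinoid ${\rm Sp}\,A'\subset D^\circ$, the module $M\widehat\otimes A'$ carries commuting actions of $\mathcal H$ and the $U_{\mathfrak p}$. It also carries continuous $A'$-linear Fourier coefficients $c(T,g)$ for $g\in G(\mathbb A_f^p)$.*

*i) The operators preserve $M^0\widehat\otimes A'$. The elements of $\mathcal H$ are power bounded, and $U_p=\prod_{\mathfrak p}U_{\mathfrak p}$ is compact.*

*ii) For an Artinian quotient $\bar A$ of $A'$, the common kernel of the boundary coefficients on $M\otimes\bar A$ is $M^0\otimes\bar A$.*

*iii) For positive $s\in N_0\mathbb Z\cap D^\circ$, the fibre at $s$ contains the classical forms of weight $(\mathbf b+2s,\mathbf b)$, compatibly with the operators and the Fourier coefficients.*

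*iv) Given $h$, for all large $s$ as in iii), the part of slope at most $h$ in the fibre of $M^0$ consists of classical cusp forms.*

*Proof.* We recall the construction. We have ${\rm Spin}(W)=SU(2,2)$ relative to $K/F$. So each connected component of the Shimura variety of $G$ is a finite quotient of a component of a PEL Shimura variety for $U(2,2)$, with the same level at $p$. The finite group and the Hecke correspondences away from $p$ act through isogenies of degree prime to $p$. The prime $p$ is unramified in $K$ and all signatures are $(2,2)$, so the ordinary locus is dense.

In a toroidal compactification, take the region where the Hasse invariant at each $\mathfrak p$ has small valuation and the level structure at $p$ is the canonical subgroup. Let $M$ be the space of sections of weight $(\mathbf b,\mathbf b)$ over this region, and $M^0$ the subspace of sections vanishing on the boundary. The correspondences preserve the region and $U_p$ contracts it, so $U_p$ is compact.

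The $c(T,g)$ with $g\in G(\mathbb A_f^p)$ are the $q$-expansion coefficients at the cusps of the region. Finitely many $g$ suffice, so we may work over a finite extension of $\mathbb Q_p$. Every boundary stratum has such a cusp in its closure, so the boundary coefficients cut out $M^0$.

By ampleness, a power of the total Hasse invariant lifts to a form ${\rm Ha}$ of parallel scalar weight $k_H$, with all $q$-expansions congruent to $1$ modulo $p$. We take $N_0$ divisible by $k_H$ and $D^\circ=\{|s|<|k_H|\}$. An element $\mathcal F\in M\widehat\otimes A'$ stands for $\mathcal F\cdot{\rm Ha}^{2s/k_H}$, which defines its Fourier coefficients. For each correspondence, the normalized ratio of the two pull-backs of ${\rm Ha}$ is close to $1$. Twisting the correspondence by the power $2s/k_H$ of this ratio defines the operators. This gives i)–iii).

Part iv) is the classicality theorem. See [BPS] when the primes above $p$ split in $K$, [Bi] for inert primes, and [BP] for all Shimura varieties of abelian type. ∎

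We shrink $\Omega$ so that $D\subset D^\circ$. Since $\mathbf b$ is fixed, $\mathcal P$ extends to a continuous $A'$-linear form on $M\widehat\otimes A'$.

## §4. Trivial zeros of Hilbert modular forms

**4.1. The congruence.** Fix an admissible $\mathbf b$.

**Lemma 4.1.1.** *There are a non-zero $\vartheta\in A$ and an eigenform $\mathbf E\in M\widehat\otimes A$ with eigenvalues $\lambda$, boundary coefficients $\vartheta\mathcal Lc_{T,g}$ and period $\mathcal P(\mathbf E)=\vartheta\mu$.*

*Proof.* The operator $U_p-\lambda(U_p)$ is the sum of an invertible operator and an operator of finite rank. So its kernel and cokernel are finite over $A$, and its kernel commutes with specialization outside finitely many $s$. The $\lambda$-eigenspace $N$ is cut out of this kernel by finitely many operators. Hence almost all the forms $E_y$ lie in the specializations of $N$.

Form the matrix whose columns list the boundary coefficients and the period of the elements of a basis of $N$. Add the column $(\mathcal Lc_{T,g},\mu)$. At infinitely many $s$, the new column lies in the span of the others. The same is therefore true over the fraction field of $A$. It remains to clear denominators. ∎

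Let $\mathcal X\to D^\circ$ be the eigencurve of $M^0$ [Bu]. Let $\mathcal C\subset\mathcal X$ be the subspace cut out by the annihilator of $\mathcal P$. Locally, $\mathcal O(\mathcal C)$ is the Hecke module generated by $\mathcal P$ in the dual of a slope subspace. So it is finite and flat over an affinoid of $D^\circ$, and $\mathcal C^{\rm red}$ is a union of irreducible components of $\mathcal X^{\rm red}$.

Call a point of $\mathcal C$ *classical* if it comes from a representation $\Pi$ as in Proposition 3.3.1 and satisfies the inequality of part iii) for all $\mathfrak p$. Every irreducible component of $\mathcal C$ contains an affinoid with infinitely many classical points. Indeed, the image of the component in $D^\circ$ is Zariski open, the slope is locally constant, and Proposition 3.4.1 iv) applies. Moreover, on such an affinoid, $\mathcal P$ is non-zero on the generalized eigenspace of all but finitely many points.

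By [Ch1, Proposition 7.1.1], the traces of the $\rho_\Pi$ interpolate to a continuous pseudocharacter $\mathsf t:G_S\to\mathcal O(\mathcal C^{\rm red})$.

Now let $z\in\{\mathbf b\}\times D$ be a zero of $\mathcal L\in A$, of order $n$. Let $\mathcal O=L[[\varpi]]$ be the completed local ring of $D$ at $z$.

**Lemma 4.1.2.** *There is a point $\mathfrak z\in\mathcal C$ above $z$ such that $\lambda$ induces a homomorphism $\widehat{\mathcal O}_{\mathcal C,\mathfrak z}\to\mathcal O/\varpi^n$.*

*Proof.* Let $j={\rm ord}_z\vartheta$. By Proposition 3.4.1 ii), $\mathbf E$ is cuspidal modulo $\varpi^{n+j}$. It is an eigenvector of $U_p$ with invertible eigenvalue, so it lies in the reduction of a slope subspace. If a Hecke operator $h$ annihilates $\mathcal P$ on this subspace, then
$$\lambda(h)\,\vartheta\mu=\mathcal P(h\mathbf E)\equiv0\pmod{\varpi^{n+j}}.$$
Hence $\lambda(h)\equiv0\pmod{\varpi^n}$. ∎

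Let $\mathbb T\subset\widehat{\mathcal O}_{\mathcal C,\mathfrak z}$ be the $\mathcal O$-algebra generated by $\mathcal H$. It is local, finite and flat over $\mathcal O$. The algebra $\mathcal H$ acts semisimply on classical cusp forms, and hence generically on every component (as in [Ch2, Proposition 3.9]). So $\mathbb T$ is reduced. By the Chebotarev theorem, $\mathsf t$ takes its values in $\mathbb T$.

Let $I$ be the kernel of $\lambda:\mathbb T\to\mathcal O/\varpi^n$. By (8),
$$\mathbb T/I=\mathcal O/\varpi^n,\qquad\mathsf t\equiv{\rm tr}\,\mathbf V+1+{\rm tr}\,\mathbf V^*\pmod I.\tag{13}$$

**4.2. Construction of Selmer classes.** We shrink $\Omega$ so that $a_{\mathfrak p}$ and $a_{\mathfrak p}+b_{\mathfrak p}$ do not vanish on it, and so that the following lemma holds.

**Lemma 4.2.1.** *If $D$ is small and $s\in D\smallsetminus\{0\}$, then a class in $H^1(G_S,\varepsilon^{-1}\langle\chi\rangle^{-2s})$ which vanishes at all $\mathfrak p\in\Sigma$ is zero.*

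*Proof.* Let $F_\infty$ be the field cut out by $\varepsilon$ and $\chi$. The character is non-trivial, so the class is determined by its restriction to $F_\infty$. This restriction is an equivariant homomorphism which is trivial at $p$. It is also unramified at each $v\in S$, because for small $s$ the character differs from $\chi$ on $G_{F_v}$. So it factors through the unramified Iwasawa module. That module is finitely generated and torsion, so only finitely many characters occur in it. ∎

Call a point of $\Omega$ *generic* if $s\neq0$ and, for every $\mathfrak p$, neither $\delta_{\mathfrak p}^2$ nor $\delta_{\mathfrak p}/\delta'_{\mathfrak p}$ lies in $x^{\mathbb N}$. At such a point $\delta_{\mathfrak p}$ and $\delta_{\mathfrak p}\delta'_{\mathfrak p}=\varepsilon\langle\chi\rangle^{2s}$ do not lie in $x^{\mathbb N}$ either.

**Proposition 4.2.2.** *If the zero $z$ is generic, then ${\rm ord}_z\,\mathcal L^{\rm alg}(\mathbf b,s)\geqslant n$.*

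*Proof.* 1) *Lattices.* By [BC, Lemma 7.8.11], each affinoid of $\mathcal C^{\rm red}$ has a finite cover by a smooth curve on which $\mathsf t$ is the trace of a locally free representation $\Lambda$. Almost all fibres of $\Lambda$ are semisimple. Let $\widetilde\delta_{\mathfrak p}$ be the character of weight $a_{\mathfrak p}$ given on $\mathbb Z_p^*$ by the formula in 1.2 ii), with $\widetilde\delta_{\mathfrak p}(p)=\eta(\mathfrak p)U_{\mathfrak p}$.

The following three conditions are Zariski closed, and by Proposition 3.3.1 they hold at almost all classical points. So they hold on every component.

- The semisimplification is orthogonal. This condition is closed by the invariant theory of $O_5$ [Pro].
- The Sen polynomial at $\mathfrak p$ is $X(X^2-a_{\mathfrak p}^2)(X^2-b_{\mathfrak p}^2)$.
- There is a non-zero map $\mathcal R(\widetilde\delta_{\mathfrak p})\to\mathbf D_{\mathfrak p}(\Lambda)$. This condition is closed because the Herr complex is perfect.

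Over a smooth curve, the module of maps in the third condition is then non-zero and saturated. So a local generator is non-zero in the fibre.

Completing at the points above $\mathfrak z$, we obtain an embedding of $\mathbb T$ in a finite product of discrete valuation rings $(\mathcal O_i,\mathfrak m_i)$, together with lattices $\Lambda_i$ of rank five. For all $j\geqslant 1$, the module $\mathbf D_{\mathfrak p}(\Lambda_i/\mathfrak m_i^j)$ contains a $\widetilde\delta_{\mathfrak p}$-eigenvector which is non-zero modulo $\mathfrak m_i$. We enlarge $L$ so that all residue fields equal $L$.

2) *The local condition.* Let $N$ be a finite-dimensional representation of $G_S$ whose composition factors lie in $\{\mathbf V_z,1,\mathbf V_z^*\}$. These three representations are distinct because $s\neq0$. Let $J_{\mathfrak p}(N)$ be the generalized eigenspace of $(\varphi,\Gamma)$ in $\mathbf D_{\mathfrak p}(N)$ for the character $\delta_{\mathfrak p}(z)$. The functor $J_{\mathfrak p}$ is left exact.

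By Section 1.1, the corresponding generalized eigenspace in $\mathcal R(\delta)$ is a line if $\delta_{\mathfrak p}(z)/\delta\in x^{\mathbb N}$, and is zero otherwise. Since $z$ is generic,
$$\dim J_{\mathfrak p}(\mathbf V_z)=1,\qquad J_{\mathfrak p}(1)=J_{\mathfrak p}(\mathbf V_z^*)=0.$$
Therefore $\dim J_{\mathfrak p}(N)$ is at most the multiplicity of $\mathbf V_z$ in $N$.

Call $N$ *full* if equality holds for all $\mathfrak p$. By left exactness, sums and subquotients of full representations are full, and $J_{\mathfrak p}$ is exact on them. By step 1, each $\Lambda_i/\mathfrak m_i^j$ is full.

3) *Matrix coefficients.* Let $\mathcal Q=\prod_i{\rm Frac}\,\mathcal O_i$ and let $R$ be the image of $\mathbb T[G_S]$ in ${\rm End}(\mathcal Q^5)$. After a finite extension of $\mathcal Q$, the group $G_S$ preserves a non-degenerate symmetric form on $\mathcal Q^5$.

By [BC, Theorem 1.4.4 and Lemma 1.8.2], $R$ is a generalized matrix algebra. Its blocks $+,0,-$ correspond to $\mathbf V_z,1,\mathbf V_z^*$, and the idempotents can be chosen so that adjunction exchanges $+$ and $-$. Choose a basis $\mathsf v_1,\mathsf v_2$ of the block $+$ adapted to its matrix units. Take the dual basis $\mathsf v_1^*,\mathsf v_2^*$ of the block $-$, and a vector $\mathsf v_0$ of norm one in the block $0$.

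The $(i,j)$-block of $R$ consists of all matrices with entries in a finitely generated $\mathbb T$-module $B_{ij}\subset\mathcal Q$, and $B_{ii}=\mathbb T$. Adjunction gives $B_{0+}=B_{-0}$. We call this module $B$, so that $B^2\subset B_{-+}$. By (13) and [BC, Proposition 1.5.1], we have $B_{ij}B_{ji}\subset I$ for $i\neq j$, and the diagonal blocks modulo $I$ are $\mathbf V$, $1$ and $\mathbf V^*$ modulo $\varpi^n$.

The module
$$R\mathsf v_1=\mathbb T\mathsf v_1\oplus\mathbb T\mathsf v_2\oplus B\mathsf v_0\oplus B_{-+}\mathsf v_1^*\oplus B_{-+}\mathsf v_2^*$$
embeds in $\bigoplus_i\Lambda_i$. By the Artin–Rees lemma, its quotients of finite length are full. It is generated by a vector of the block $+$, so its only simple quotient is $\mathbf V_z$.

4) *We have $B_{-+}=B^2$.* Suppose not, and choose a non-zero $\mathbb T$-linear map $\ell:B_{-+}/B^2\to L$. It defines a quotient $N$ of $R\mathsf v_1$ which is a non-split extension
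$$0\to\mathbf V_z^*\to N\to\mathbf V_z\to0,$$
with cocycle $g\mapsto\ell(g_{-+})\,\bar g_{++}^{-1}$. Orthogonality of $g$ gives
$${}^tg_{++}\,g_{-+}+{}^tg_{-+}\,g_{++}=-{}^tg_{0+}\,g_{0+}\equiv0\pmod{B^2}.$$
So the cocycle is alternating. It defines a non-zero class $c\in H^1(G_S,\wedge^2\mathbf V_z^*)$.

Since $N$ is full, the inclusion $\mathcal R(\delta_{\mathfrak p})\subset\mathbf D_{\mathfrak p}(\mathbf V_z)$ lifts to $\mathbf D_{\mathfrak p}(N)$. So $c$ vanishes in the cohomology of the middle term of
$$0\to\mathbf D_{\mathfrak p}(\wedge^2\mathbf V_z^*)\to\mathbf D_{\mathfrak p}(\mathbf V_z^*)(\delta_{\mathfrak p}^{-1})\to\mathcal R(\delta_{\mathfrak p}^{-2})\to0.$$
As $z$ is generic, $H^0(\mathcal R(\delta_{\mathfrak p}^{-2}))=0$. Hence $c$ vanishes at every $\mathfrak p$, contradicting Lemma 4.2.1.

5) *The $\mathbb T$-module $B$ is faithful.* Suppose that $B$ projects to zero in some ${\rm Frac}\,\mathcal O_i$. By step 4 so does $B_{-+}$. Then $\mathsf v_1,\mathsf v_2$ span a subrepresentation, which gives a saturated sublattice $\Lambda'\subset\Lambda_i$ lifting $\mathbf V_z$.

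The five Sen weights are distinct modulo $\mathfrak m_i$, so the weights of $\Lambda'$ are $a_{\mathfrak p}$ and $-b_{\mathfrak p}$. Thus $\det\Lambda'\cdot(\det\mathbf V)^{-1}$ takes values in $1+\mathfrak m_i$ and has weight zero at all $\mathfrak p$. Its logarithm is unramified at $p$, and so vanishes by class field theory.

Fix $v\notin S\cup\Sigma$. We have shown that $\varepsilon\langle\chi\rangle^{2s}({\rm Fr}_v)$ is a product of two eigenvalues of ${\rm Fr}_v$ on $\Lambda_i$. This is an analytic condition on $\mathsf t$, so it holds on a whole irreducible component of $\mathcal C$. At a classical point of that component, this number has absolute value $q_v^{-2s}<q_v^{-1}$. This contradicts Proposition 3.3.1 i).

6) *Conclusion.* Put $\bar B=B/IB$ and $\bar A=\mathcal O/\varpi^n$. The Fitting ideal of the faithful module $B$ is zero. So the Fitting ideal of $\bar B$ over $\bar A$ is zero, and $\bar B$ has length at least $n$.

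By step 4, $B_{0-}B_{-+}=B_{0-}B_{-0}B\subset IB$. Hence $R\mathsf v_1$ has a quotient
$$0\to\bar B\to N\to\mathbf V\otimes\bar A\to0,$$
where $G_S$ acts trivially on $\bar B$. Pushing out defines a map
$${\rm Hom}_{\bar A}(\bar B,\bar A)\to H^1(G_S,\mathbf V^*\otimes\bar A).$$
It is injective, because $N$ has no non-zero quotient with trivial action.

Since $N$ is full and $J_{\mathfrak p}(\bar B)=0$, we have $J_{\mathfrak p}(N)\simeq J_{\mathfrak p}(\mathbf V\otimes\bar A)$. So $\mathcal R_{\bar A}(\delta_{\mathfrak p})$ lifts to $\mathbf D_{\mathfrak p}(N)$, and our classes vanish in $H^1(\mathcal R_{\bar A}(\delta_{\mathfrak p}^{-1}))$. By (5), the kernel of $\Theta\otimes\bar A$ has length at least $n$. Putting $\Theta$ in diagonal form over $\mathcal O$ gives ${\rm ord}_z\det\Theta\geqslant n$. ∎

**4.3. The main result.**

**Theorem 4.3.1.** *The function $\mathcal L$ divides $\mathcal L^{\rm alg}$ near $o$.*

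*Proof.* By Lemma 1.3.2, $\mathcal L(\mathbf m,s)$ is not identically zero. After shrinking $\Omega$, Weierstrass preparation writes $\mathcal L$ as a unit times a monic polynomial $\mathsf P\in\mathcal O(\Delta)[s]$ whose roots lie in $D$. Write
$$\mathcal L^{\rm alg}=\mathsf Q\,\mathsf P+\mathsf R,\qquad\mathsf R\in\mathcal O(\Delta)[s],\quad\deg\mathsf R<\deg\mathsf P.$$

We claim that the non-generic zeros of $\mathsf P$ lie in an analytic set of dimension less than $d$. There are three cases.

- On $s=0$, this follows from Lemma 1.3.2.
- If $\delta_{\mathfrak p}^2=x^i$, then $i=2h_{\mathfrak p}$. If this locus contains $o$, it is given by $a_{\mathfrak p}=m_{\mathfrak p}$ and $\alpha_{\mathfrak p}^2=p^{2m_{\mathfrak p}}$. By Lemma 1.3.2 it has codimension two in $\Omega$.
- If $\delta_{\mathfrak p}/\delta'_{\mathfrak p}=x^i$, then again $i=2h_{\mathfrak p}$. This locus does not contain $o$, because $\alpha_{\mathfrak p}\neq\beta_{\mathfrak p}$.

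The loci which do not contain $o$ are removed by shrinking $\Omega$. This proves the claim.

The zero set of $\mathsf P$ is finite over $\Delta$. So for $\mathbf b$ outside a proper analytic subset of $\Delta$, all roots of $\mathsf P(\mathbf b,s)$ are generic. If such a $\mathbf b$ is admissible, Proposition 4.2.2 shows that $\mathsf P(\mathbf b,s)$ divides $\mathcal L^{\rm alg}(\mathbf b,s)$, and so $\mathsf R(\mathbf b,s)=0$. These $\mathbf b$ are Zariski dense in $\Delta$. Hence $\mathsf R=0$. ∎

Theorems A and B follow from Theorem 4.3.1 and Proposition 2.2.1.

**Corollary 4.3.2.** *Assume (R) and (S). Then $L_{p,\alpha}(\pi,s)$ vanishes to order at least $r$ at $s=1$, with equality if and only if $\ell_\alpha(\pi)\neq0$. In all $d+1$ variables, $\mathcal L$ is the product of the determinant (6) and a unit whose value at $o$ is $\mathcal E^+\widetilde L(\pi,1)$.*
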